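\documentclass{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\sHom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
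\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\level}{level}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{The level and the rank of a differential module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a differential module of rank $b$ with a free flag over a regular
$\Q$-algebra has level less than $2\sqrt b+6$, and that this is optimal up to a
factor of two. Thus the quadratic growth given by the Evans--Griffith syzygy
theorem for resolutions persists for all finite free complexes and for
differential modules with free flags. The same method gives a superlinear bound
in the rank problem of Avramov, Buchweitz and Iyengar over every noetherian local
ring, singular or not. In dimension $d$, the bound has order $d^2$ in residue
characteristic zero and order $d^{3/2}$ in general. The main idea is to shorten a
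flag on a blow-up, and to control the cost of doing so by vanishing theorems.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $R$ be a regular local ring containing a field, and let $M$ be a finitely
generated module of projective dimension $n$. The syzygy theorem of Evans and
Griffith \cite{EG} states that the $i$th syzygy of $M$ has rank at least $i$ for
$i<n$. The total rank of a free resolution of $M$ therefore grows at least
quadratically with $n$, and by a construction of Bruns \cite{Bruns} it need not
grow faster.

In this paper, we will extend this relation between length and rank to complexes
with arbitrary homology, and to objects which have no homological grading at all.
Our setting is that of Avramov, Buchweitz and Iyengar \cite{ABI}.

\begin{definition}
A \textbf{differential module} over a commutative ring $R$ is an $R$-module $F$
with an endomorphism $D$ such that $D^2=0$. Its homology is $H(F)=\ker D/\im D$.
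A \textbf{flag with $n$ layers} is a filtration
\[ 0=F_0\subset F_1\subset\dots\subset F_n=F,\qquad D(F_i)\subset F_{i-1}, \]
whose quotients are finitely generated and projective. The flag is \textbf{free}
if the quotients are free. The \textbf{level} of $F$ is the least $n$ such that
$F$ is a retract, up to homotopy, of a differential module having a flag with $n$
layers.
\end{definition}

A differential module of rank $b$ with a free flag is the same thing as a
strictly upper triangular $b\times b$ matrix of square zero. Bounded complexes of
finite free modules give examples. So do the differential graded modules over
polynomial rings which arise from actions of tori. The level, a version of the
invariant studied in \cite{ABIM}, is the substitute for projective dimension in
this generality.

The level is at most $b$. Over a domain, counting the rank of $D$ improves this
to $b/2+1$, and over singular domains nothing better is true
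(Example~\ref{ex:singular}). Our first result determines the order of growth over
regular rings of characteristic zero.

\begin{theorem}\label{thm:level}
Let $R$ be a regular noetherian $\Q$-algebra, and let $F$ be a differential
$R$-module of rank $b\geq1$ with a free flag. Then
\[ \level F\leq 4\lceil\sqrt b/2\rceil+2<2\sqrt b+6. \]
For every $b\geq2$, there is such an $F$ of rank at most $b$, over a suitable
regular local $\Q$-algebra, with $\level F>\sqrt b$.
\end{theorem}

Our second result concerns the \emph{rank problem}. Suppose that $R$ is a
noetherian local ring of dimension $d$, that $F$ has a free flag, and that $H(F)$
is nonzero and of finite length. How small can the rank of $F$ be? It is shown in
\cite{ABI} that the rank is at least $2d$; the proof uses big Cohen--Macaulay
modules, which always exist by \cite{Andre}. Motivated by conjectures of
Carlsson and Halperin on free actions of tori (see \cite{AP, Amann} for linear
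bounds in that setting), the authors of \cite{ABI} conjectured the bound $2^d$.
Iyengar and Walker \cite{IW} disproved this for $d\geq8$ in characteristic
different from two. Recently VandeBogert \cite{VdB} proved it for regular rings
of characteristic two. For a general local ring the order of growth is open, and
we know of no published bound which is better than linear. We prove the following.

\begin{theorem}\label{thm:rank}
Let $R$ be a noetherian local ring of dimension $d$. Let $F$ be a differential
$R$-module of rank $b$ with a free flag, such that $H(F)$ is nonzero and of
finite length.
\begin{enumerate}
\item If $R$ contains $\Q$, then $d<2\sqrt b+5$. Thus $b>(d-5)^2/4$ for $d\geq5$.
\item For any $R$, we have $b>2\lfloor d/3\rfloor\,\lfloor\sqrt{d/6}\rfloor$.
\end{enumerate}
\end{theorem}

No hypothesis is made on the singularities of $R$. The second bound includes
mixed characteristic and does not depend on the residue characteristic. By
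localization, the theorem holds over any noetherian ring when $H(F)\neq0$, with
$d$ the height of any minimal prime of the support of $H(F)$.

Theorem~\ref{thm:rank} shows that the growth in the rank problem is superlinear
over all rings, but it does not determine that growth. In particular, we do not
prove an exponential bound. We also do not know whether Theorem~\ref{thm:level}
holds in positive characteristic.

Both proofs start by cutting the given flag into blocks of size about $m$. After
a blow-up, each block acquires a flag with only two layers, which are vector
bundles. We thus obtain a flag with about $2b/m$ layers. The new layers are no
longer free, but in characteristic zero their cohomology differs from that of a
free module in only about $m$ degrees. The essential point is that this error is
incurred once in total, and not once for each block. Taking $m$ of order
$\sqrt b$ balances the two terms.

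Several ingredients are borrowed. Splitting a complex into vector bundles on a
blow-up is classical; compare the graph construction in \cite[\S18.1]{Fulton}.
The use of Grauert--Riemenschneider vanishing in place of a Cohen--Macaulay module
is due to Roberts \cite{Roberts}; see also \cite{IMSW}. Our estimates in
characteristic zero are relative forms of the theorems of Griffiths and Le Potier
\cite[\S7.3]{Laz}, and Ein \cite{Ein} observed that Le Potier's theorem is related
to the syzygy theorem. In positive and mixed characteristic we use the vanishing
theorem of Bhatt \cite{Bhatt, BMP}.

\subsection*{Conventions}
Complexes are indexed cohomologically, except for free resolutions. A subbundle
of a vector bundle is required to have locally free quotient.

\section{Differential modules}

In this section, we collect the elementary facts about flags that we need. Most
of them can be found in \cite{ABI}.

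\subsection{Homotopies}

A morphism of differential modules is a linear map commuting with $D$. It is
\emph{nullhomotopic} if it has the form $Dh+hD$. We call $F$ \emph{contractible}
if its identity is nullhomotopic, and \emph{acyclic} if $H(F)=0$. Mapping cones
and their long exact sequences are formed as for complexes.

\begin{lemma}\label{lem:lift}
Suppose that $F$ has a flag. Every morphism from $F$ to an acyclic differential
module is nullhomotopic. Consequently, a quasi-isomorphism $N\to N'$ induces a
bijection on homotopy classes of morphisms out of $F$. If $F$ is acyclic, it is
contractible.
\end{lemma}

\begin{proof}
Let $f\colon F\to A$ be a morphism with $A$ acyclic. The module $F_1$ is
projective, and $f(F_1)$ consists of cycles, hence of boundaries. We can therefore
write $f|_{F_1}=Dh$. Extend $h$ linearly to $F$. Then $f-(Dh+hD)$ factors through
$F/F_1$, and we conclude by induction on the number of layers. For the other
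assertions, take $A$ to be a mapping cone, or $F$ itself.
\end{proof}

\begin{lemma}\label{lem:nak}
Let $(R,\m,k)$ be local, and let $F$ be a finite free differential module with
$H(F)\neq0$. Then $H(F\otimes k)\neq0$.
\end{lemma}

\begin{proof}
Otherwise $F\otimes k$ is contractible. Lifting a contraction gives a map $h$ with
$Dh+hD\equiv\id$ modulo $\m$. Then $Dh+hD$ is a nullhomotopic automorphism of $F$,
so $H(F)=0$.
\end{proof}

Let $(X,\partial)$ be a bounded complex with a chain endomorphism $\delta$ of
square zero. We write $\Tot X$ for the differential module $\bigoplus_q X^q$ with
differential
\begin{equation}\label{eq:tot}
\Delta=\partial+(-1)^q\delta\quad\text{on }X^q.
\end{equation}
If $F$ has a flag, the functor $X\mapsto\Tot(X\otimes F)$, with
$\delta=1\otimes D$, takes quasi-isomorphisms of bounded complexes to
quasi-isomorphisms. This is clear when there is one layer, and follows in general
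by induction.

\subsection{Complexes}

A bounded complex $G$ of finite free modules gives a differential module
$\bigoplus_iG^i$ with a free flag. We write $\level G$ for its level. Recall that
a morphism in the derived category of $R$ is a \emph{ghost} if it is zero on
cohomology.

\begin{lemma}\label{lem:ghost}
If $\level G\leq n$, then every composite of $n$ ghosts with source $G$ is zero.
\end{lemma}

\begin{proof}
To a differential module $N$, associate the complex
$\widetilde N=(\cdots\to N\xrightarrow{D}N\to\cdots)$. This construction preserves
homotopy retracts, and $G$ is a direct summand of the complex associated to
$\bigoplus_iG^i$. It is therefore enough to treat $\widetilde N$, where $N$ has a
flag with $n$ layers. The first layer is a complex of projectives with zero
differential, so any ghost vanishes on it. The first ghost thus factors through
$\widetilde{N/N_1}$. The composite of the resulting map with the second ghost is
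again a ghost, and we continue by induction.
\end{proof}

\section{Shortening a flag}

Let $R$ be a noetherian domain with fraction field $K$. Let $F$ be a differential
module with a basis $e_1,\dots,e_b$ in which $D$ is strictly upper triangular. The
following construction is used throughout the paper.

\begin{construction}\label{con:short}
Choose integers $m_1,\dots,m_t\geq0$ with sum $b$, and put
\[ s_j=\lfloor m_j/2\rfloor,\qquad q_j=\lceil m_j/2\rceil. \]
Let $F^{(j)}$ be the span of the first $m_1+\dots+m_j$ basis vectors. The
\emph{block} $V_j=F^{(j)}/F^{(j-1)}$ is a free differential module of rank $m_j$;
call its differential $D_j$. Since $D_j^2=0$, there is a subspace of
$V_j\otimes K$ of dimension $s_j$ which contains the image of $D_j$ and is
contained in its kernel.

A choice of such subspaces is a $K$-point of $\prod_j\Gr(s_j,m_j)_R$. Let $Y_0$ be
its closure, with the reduced structure. Then $Y_0$ is integral, and it is
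projective and birational over $\Spec R$. On $Y_0$ we have tautological sequences
\[ 0\to S_j\to V_j\otimes\cO\to Q_j\to0, \]
where $S_j$ and $Q_j$ have ranks $s_j$ and $q_j$. The maps
$S_j\to V_j\otimes\cO$ and $V_j\otimes\cO\to Q_j$ induced by $D_j$ are maps of
vector bundles which vanish at the generic point, so they vanish.

Put $\cF=F\otimes\cO$ and $\cF_{2j}=F^{(j)}\otimes\cO$. Let
$\cF_{2j-1}\subset\cF_{2j}$ be the inverse image of $S_j$. We obtain subbundles
\begin{equation}\label{eq:flag}
0=\cF_0\subset\cF_1\subset\dots\subset\cF_{2t}=\cF,\qquad D\cF_i\subset\cF_{i-1},
\end{equation}
whose quotients $E_i=\cF_i/\cF_{i-1}$ are
\[ E_{2j-1}=S_j,\qquad E_{2j}=Q_j. \]
We use the same notation for the pullbacks of these bundles to any scheme over
$Y_0$.
\end{construction}

In characteristic zero it is efficient to make the blocks largest in the middle
of the flag.

\begin{definition}
Let $u\geq1$. We say that the blocks have \textbf{type $u$} if $t=2u-1$ and
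$m_j\leq2\min(2j,\,4u-2j)$ for all $j$.
\end{definition}

These upper bounds sum to $4u^2$. Blocks of type $u$ can therefore be chosen
whenever $b\leq4u^2$, and they satisfy
\begin{equation}\label{eq:type}
q_j\leq2j,\qquad s_j\leq4u-2j.
\end{equation}

\section{Vanishing theorems}

We now estimate the cohomology of the bundles $E_i$ and $\sHom(E_a,E_c)$. Each
estimate involves at most two blocks, although $Y_0$ depends on all of them.

\subsection{Characteristic zero}\label{sec:zero}

In this subsection, $R$ is a domain containing $\Q$ which is either complete
noetherian local or of finite type over $\Q$. Fix a dualizing complex for $R$. For
a regular integral scheme $P$ proper over $R$, let $\omega_P$ be the line bundle
which is the nonzero cohomology sheaf of the induced dualizing complex. We use the
following form of Kawamata--Viehweg vanishing.

\begin{theorem}[{Murayama \cite[Theorems A and B]{Mur}}]\label{thm:KV}
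Let $P\to\Spec R$ be proper and surjective, with $P$ regular and integral. Let
$\cL$ be a semiample line bundle on $P$ which is big on the generic fiber. Then
$H^i(P,\omega_P\otimes\cL)=0$ for $i>0$.
\end{theorem}

Let $Y$ be regular and integral, and proper and birational over $\Spec R$. Write
$\omega=\omega_Y$.

\begin{definition}
A \textbf{Griffiths bundle} on $Y$ is a finite direct sum of bundles
\[ \bigotimes_{\nu=1}^r\bigl(\Sym^{k_\nu}G_\nu\otimes\det G_\nu\bigr), \]
where $r,k_\nu\geq0$ and the $G_\nu$ are globally generated bundles of positive
rank. For a vector bundle $\cE$, let $\eta(\cE)$ be the least $n$ for which there
is an exact sequence $0\to\cE\to W^0\to\dots\to W^n\to0$ with all $W^i$ Griffiths.
\end{definition}

Trivial bundles are Griffiths, and so are tensor products of Griffiths bundles.
Tensoring resolutions, we find that
$\eta(\cE\otimes\cE')\leq\eta(\cE)+\eta(\cE')$.

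\begin{lemma}\label{lem:griffiths}
We have $H^i(Y,\omega\otimes\cE)=0$ for $i>\eta(\cE)$.
\end{lemma}

\begin{proof}
It suffices to treat
$\cE=\bigotimes_\nu(\Sym^{k_\nu}G_\nu\otimes\det G_\nu)$. Let $\pi\colon P\to Y$
be the fiber product of the projective bundles $\operatorname{Proj}\Sym G_\nu$. Put
$\cL=\bigotimes_\nu\cO_\nu(k_\nu+\operatorname{rank}G_\nu)$. The formula for the
canonical bundle of a projective bundle gives
\[ \mathrm{R}\pi_*(\omega_P\otimes\cL)\simeq\omega\otimes\cE. \]
The line bundle $\cL$ is globally generated. The generic fiber of $P\to\Spec R$ is
a product of projective spaces, possibly a point, and $\cL$ is ample there. Now
apply Theorem~\ref{thm:KV}.
\end{proof}

\begin{lemma}\label{lem:eta}
Let $0\to S\to V\to Q\to0$ be an exact sequence of vector bundles on $Y$, with $V$
trivial and with $S,Q$ of ranks $s,q$. Then
\[ \eta(S),\ \eta(Q)\leq q,\qquad \eta(S^\vee),\ \eta(Q^\vee)\leq s. \]
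\end{lemma}

\begin{proof}
By duality it suffices to prove the first two inequalities. They are clear if $s$
or $q$ is zero. Otherwise $G=S^\vee$ is globally generated of positive rank. The
sequence $0\to Q^\vee\to V^\vee\to G\to0$ has an exact Koszul complex
\[ 0\to\Lambda^{q-1}Q^\vee\to\Lambda^{q-1}V^\vee\to\Lambda^{q-2}V^\vee\otimes G
\to\dots\to\Sym^{q-1}G\to0. \]
Tensor it with $\det Q\cong\det G$. The first term becomes $Q$, and the others
become Griffiths bundles. Thus $\eta(Q)\leq q-1$. Splicing with
$0\to S\to V\to Q\to0$ gives $\eta(S)\leq q$.
\end{proof}

By resolution of singularities \cite{Hironaka, Temkin}, we can take $Y$ to be a
resolution of the scheme $Y_0$ of Construction~\ref{con:short}.

\begin{proposition}\label{prop:amp}
Suppose that the blocks have type $u$, and that $Y$ is a resolution of $Y_0$.
Then, for all $a$ and $c$,
\[ \eta(E_a)\leq a+1,\qquad \eta(E_c^\vee)\leq4u-c,\qquad
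\eta(E_a\otimes E_c^\vee)\leq4u+1+a-c. \]
\end{proposition}

\begin{proof}
If $a\in\{2j-1,2j\}$, then $\eta(E_a)\leq q_j\leq2j\leq a+1$ by
Lemma~\ref{lem:eta} and \eqref{eq:type}. Similarly, if $c\in\{2j-1,2j\}$, then
$\eta(E_c^\vee)\leq s_j\leq4u-2j\leq4u-c$. The last inequality is the sum of the
first two.
\end{proof}

\subsection{Depth}

Let $(R,\m)$ be a noetherian local ring, and let $Y$ be a quasi-compact separated
$R$-scheme. For a vector bundle $\cE$ on $Y$, put
\[ \depth\cE=\inf\{\,i:H^i(\RG_\m\RG(Y,\cE))\neq0\,\}. \]
An extension of bundles of depth at least $n$ has depth at least $n$.

For the rest of this section, $R$ is a complete noetherian local domain of
dimension $d$. In the situation of \S\ref{sec:zero}, Grothendieck duality and
local duality identify the Matlis dual of $H^i(\RG_\m\RG(Y,\cE))$ with
$H^{d-i}(Y,\omega\otimes\cE^\vee)$. Hence
\begin{equation}\label{eq:depth}
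\depth\cE\geq d-\eta(\cE^\vee).
\end{equation}
In positive residue characteristic, the resolution is replaced by an absolute
integral closure.

\begin{theorem}\label{thm:plus}
Let $Y_0$ be integral, and projective and birational over $\Spec R$. If $R$
contains $\Q$, let $Y$ be a resolution of $Y_0$. Otherwise, let $Y$ be the
normalization of $Y_0$ in an algebraic closure of its function field. Then, for
every semiample line bundle $\cL$ on $Y_0$, the pullback of $\cL^{-1}$ to $Y$ has
depth at least $d$.
\end{theorem}

Here $\cL$ is automatically big over $R$, because the generic fiber is a point.
In the first case the statement is dual to Theorem~\ref{thm:KV}. In the second it
is the vanishing theorem of Bhatt \cite{Bhatt}, in the form given in
\cite[Proposition 4.2]{BMP}; in equal characteristic it goes back to Hochster and
Huneke \cite{HH}. In both cases $Y$ is quasi-compact and separated, and it has a
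point over $\m$.

\begin{lemma}\label{lem:crude}
Let $Y\to Y_0$ be as in Theorem~\ref{thm:plus}. Let $Y_0\to Z$ be an $R$-morphism
to a projective $R$-scheme whose fibers have dimension at most $g$. Then the
pullback to $Y$ of any vector bundle $\cE$ on $Z$ has depth at least $d-g$.
\end{lemma}

\begin{proof}
Choose an exact sequence of vector bundles on $Z$,
\[ 0\to N\to W_g\to\dots\to W_0\to\cE\to0, \]
in which each $W_i$ is a direct sum of inverses of ample line bundles. Its class
lies in $H^{g+1}(Z,\cE^\vee\otimes N)$, which is zero. Hence $\cE$ is a retract, in
the derived category, of the complex $W_g\to\dots\to W_0$ in degrees
$-g,\dots,0$. Pull back to $Y$. Each term has depth at least $d$ by
Theorem~\ref{thm:plus}, and the claim follows.
\end{proof}

\section{The rank inequality}

In this section, we prove Theorem~\ref{thm:rank}. We first give a form of the New
Intersection Theorem for flags of vector bundles. It is here that the errors from
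different blocks fail to accumulate.

\subsection{Flags of vector bundles}\label{sec:cech}

Let $(R,\m,k)$ be a noetherian local ring, and let $Y$ be a quasi-compact
separated $R$-scheme with a point $y$ over $\m$. Choose a finite affine open cover
$\{U_\alpha\}$ of $Y$ with $y\in U_1$, and generators $x_1,\dots,x_n$ of $\m$. For
a vector bundle $\cE$, let $\Psi(\cE)$ be its alternating \v{C}ech complex, and put
\[ \Phi(\cE)=\bigotimes_{i=1}^n\bigl(R\to R[1/x_i]\bigr)\otimes_R\Psi(\cE), \]
where each factor $R\to R[1/x_i]$ is in degrees $0$ and $1$.

Both functors are exact, and both take values in bounded complexes in nonnegative
degrees. They compute $\RG(Y,\cE)$ and $\RG_\m\RG(Y,\cE)$, respectively. There are
natural maps of complexes
\[ \Phi(\cE)\to\Psi(\cE)\to\cE(y), \]
where the fiber $\cE(y)$ is placed in degree zero. The second map takes the
component on $U_1$ of a $0$-cochain and evaluates it at $y$. Let $\varepsilon$
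denote the composite.

\begin{lemma}\label{lem:chase}
Let $\cG$ be a vector bundle with an endomorphism $\delta$ of square zero. Suppose
that there are subbundles $0=\cG_0\subset\dots\subset\cG_L=\cG$ such that
\[ \delta\cG_i\subset\cG_{i-1},\qquad\depth(\cG_i/\cG_{i-1})\geq i
\qquad(1\leq i\leq L). \]
Then $\varepsilon\colon H(\Tot\Phi(\cG))\to H(\cG(y))$ is zero.
\end{lemma}

\begin{proof}
Let $z=\sum_qz_q$ be a cycle, with $z_q\in\Phi^q(\cG)$. By \eqref{eq:tot}, we have
$\partial z_q=\pm\delta z_{q+1}$ for all $q$. We show by descending induction on
$q\leq L$ that, after changing $z$ by a boundary, $z_q\in\Phi^q(\cG_q)$.

For $q=L$ there is nothing to prove. Suppose that
$z_{q+1}\in\Phi^{q+1}(\cG_{q+1})$. Then $\partial z_q\in\Phi^{q+1}(\cG_q)$, so
$z_q$ defines a cocycle of $\Phi(\cG/\cG_q)$. The bundle $\cG/\cG_q$ has depth at
least $q+1$. There is therefore $w\in\Phi^{q-1}(\cG)$ with
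$z_q-\partial w\in\Phi^q(\cG_q)$, where $w=0$ if $q=0$. Replacing $z$ by
$z-\Delta w$ completes the inductive step.

In the end $z_0=0$, and so $\varepsilon(z)=0$.
\end{proof}

We will apply the lemma to the endomorphisms of $F$. The reason is that the
identity is always a cycle with nonzero reduction modulo $\m$, whereas the map
$H(F)\to H(F\otimes k)$ may be zero.

\begin{proposition}\label{prop:NIT}
Let $F$ be a finite free differential $R$-module. Assume that
$H(F\otimes k)\neq0$ and that each $F[1/x_i]$ is contractible. Suppose that
$\cF=F\otimes\cO_Y$ has subbundles $0=\cF_0\subset\dots\subset\cF_L=\cF$ with
$D\cF_i\subset\cF_{i-1}$, and put $E_i=\cF_i/\cF_{i-1}$. Then there are indices
$a\leq c$ such that
\[ \depth\sHom(E_a,E_c)\leq c-a. \]
\end{proposition}

\begin{proof}
Give $A=\operatorname{End}(F)^{\oplus2}$ the differential
\[ \delta(f,g)=(Dg+gD,\ Df-fD). \]
One checks that $\delta^2=0$ and that $(\id,0)$ is a cycle. If $h$ is a
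contraction of $F[1/x_i]$, then every cycle $(f,g)$ of $A[1/x_i]$ is equal to
$\delta(hg,hf)$. The same formula shows that $A\otimes T$ is acyclic for every
$R[1/x_i]$-module $T$.

Put $\cH=\sHom(\cF,\cF)$, so that $\cH^{\oplus2}=A\otimes\cO_Y$. Consider the
surjection
\[ \Tot\Phi(\cH^{\oplus2})\to\Tot\Psi(\cH^{\oplus2}). \]
Its kernel has a finite filtration, by cohomological degree, whose quotients are
direct sums of modules $A\otimes T$ as above, with differential $\pm\delta$. The
surjection is therefore a quasi-isomorphism. The global section $(\id,0)$ is a
cycle of the target. We conclude that there is a cycle $z$ of the source such that
$\varepsilon(z)$ is homologous to $(\id,0)$ in $\cH(y)^{\oplus2}$.

Next, for $j\in\mathbb{Z}$, let $\cH_j\subset\cH$ consist of the maps carrying
$\cF_a$ into $\cF_{a+j}$ for all $a$. Here $\cF_i=0$ for $i\leq0$ and $\cF_i=\cF$
for $i\geq L$. These are subbundles, with $\cH_{L-1}=\cH$ and
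\[ \cH_j/\cH_{j-1}\cong\bigoplus_a\sHom(E_a,E_{a+j}). \]
Since $D$ is a section of $\cH_{-1}$, the differential $\delta$ carries
$\cH_j^{\oplus2}$ into $\cH_{j-1}^{\oplus2}$. Define
\[ \cG=(\cH/\cH_{-1})^{\oplus2},\qquad
\cG_i=(\cH_{i-1}/\cH_{-1})^{\oplus2}\quad(0\leq i\leq L). \]

Suppose that the conclusion of the proposition fails. Then
$\depth(\cG_i/\cG_{i-1})\geq i$ for all $i$. By Lemma~\ref{lem:chase}, applied to
the image of $z$, the class of $(\id,0)$ in $H(\cG(y))$ is zero. Thus, on
$F\otimes k(y)$, we have
\[ \id=Dg+gD+\nu \]
for some endomorphism $g$ and some $\nu\in\cH_{-1}(y)$. The map $\nu$ strictly
lowers a finite filtration, so it is nilpotent. Hence $Dg+gD$ is invertible, and
$H(F\otimes k(y))=0$. This contradicts $H(F\otimes k)\neq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rank}}

By Lemmas~\ref{lem:lift} and~\ref{lem:nak}, the module $F[1/x]$ is contractible
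for every $x\in\m$, and $H(F\otimes k)\neq0$. We retain only these two properties
and the triangular form of $D$. The hypotheses of Proposition~\ref{prop:NIT} on
$F$ are preserved by base change to $\widehat R/\mathfrak p$, where $\mathfrak p$
is a prime with $\dim\widehat R/\mathfrak p=d$. We may thus assume that $R$ is a
complete local domain.

(1) Put $u=\lceil\sqrt b/2\rceil$. Apply Construction~\ref{con:short} with blocks
of type $u$, and let $Y$ be a resolution of $Y_0$. By \eqref{eq:depth} and
Proposition~\ref{prop:amp}, we have
\[ \depth\sHom(E_a,E_c)\geq d-\eta(E_a\otimes E_c^\vee)\geq d-4u-1+(c-a) \]
for all $a$ and $c$. Proposition~\ref{prop:NIT} now gives $d\leq4u+1<2\sqrt b+5$.

(2) Put $\mu=\lfloor\sqrt{d/6}\rfloor$ and $t=\lfloor d/3\rfloor$, so that
$2\mu^2+2t\leq d$. Suppose that $b\leq2\mu t$. Apply
Construction~\ref{con:short} with $t$ blocks, each of size at most $2\mu$, and take
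$Y$ as in Theorem~\ref{thm:plus}. Each of the Grassmannians has relative dimension
$s_jq_j\leq\mu^2$. The bundle $\sHom(E_a,E_c)$ is pulled back from a product of two
of them. By Lemma~\ref{lem:crude},
\[ \depth\sHom(E_a,E_c)\geq d-2\mu^2\geq2t>c-a \]
for all $1\leq a\leq c\leq2t$. This contradicts Proposition~\ref{prop:NIT}. \qed

\section{The level over a regular ring}

To bound the level, we must convert the short flag on $Y$ back into a flag of
projective $R$-modules. We do this by means of a Rees construction, which combines
the position in the flag and the cohomological degree into a single grading.

\subsection{Modules over $R[\tau]$}

Let $R[\tau]$ be the associative differential graded algebra with zero
differential, where $\tau$ has degree $-1$. A right differential graded module
over it is a complex $(T,\Delta)$ with maps $\tau\colon T^n\to T^{n-1}$ which
commute with $\Delta$. The colimit
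\[ T_\infty=\varinjlim\bigl(T^0\xrightarrow{\tau}T^{-1}\xrightarrow{\tau}\cdots\bigr) \]
is a differential module, and $H(T_\infty)=\varinjlim H^n(T)$. The functor
$T\mapsto T_\infty$ preserves quasi-isomorphisms and homotopies. We write $T/\tau$
for the derived base change along $R[\tau]\to R$. It is the cone of $\tau$, and it
is the ordinary quotient when $\tau$ is injective.

We call $M$ \emph{finite cellular} if its underlying graded module is
$\bigoplus_jP^j\otimes R[\tau]$, where $P^j$ is a finitely generated projective
module in degree $j$, zero for almost all $j$. For reasons of degree,
$\Delta(P^j)$ lies in the submodule generated by the $P^i$ with $i>j$. It follows
that the $P^i$ with $i\geq j$ generate a differential graded submodule
$M_{\geq j}$. It also follows that morphisms out of $M$ lift, up to homotopy,
along quasi-isomorphisms. Finally, $M_\infty=\bigoplus_jP^j$ has a flag whose
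layers are the $P^j$.

\begin{lemma}\label{lem:cell}
Let $T$ be a differential graded $R[\tau]$-module whose cohomology is bounded
above.
\begin{enumerate}
\item If $H^i(T/\tau)=0$ for $i>n$, then $H^i(T)=0$ for $i>n$, and
$H^n(T)\cong H^n(T/\tau)$.
\item If $T/\tau$ is quasi-isomorphic to a bounded complex $P$ of finitely
generated projective modules, then $T$ has a finite cellular model with
generators $P^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use the exact sequence
\[ H^{i+1}(T)\xrightarrow{\tau}H^i(T)\to H^i(T/\tau)\to H^{i+2}(T) \]
and descending induction on $i$.

For (2), we use induction on the number of nonzero terms of $P$. If $P=0$, then
$T$ is acyclic by (1). Otherwise, let $P^n$ be the top term. By (1), the map
$P^n\to H^n(P)\cong H^n(T)$ lifts to a morphism $P^n\otimes R[\tau]\to T$. Modulo
$\tau$, this is the inclusion of the top term of $P$. Its cone $T'$ therefore has
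$T'/\tau\simeq P/P^n$, and so it has a finite cellular model $M'$ by induction.
Represent the connecting map by a morphism $M'\to(P^n\otimes R[\tau])[1]$. The
fiber of this morphism is the required model of $T$.
\end{proof}

\subsection{The upper bound}

We now prove the first assertion of Theorem~\ref{thm:level}. By Popescu's theorem
\cite[Tag 07GC]{Stacks}, the ring $R$ is a filtered colimit of smooth
$\Q$-algebras. The matrix $D$ is defined, and has square zero, over one of them.
Flags and homotopy retracts are preserved by base change. Treating the connected
components separately, we may therefore assume that $R$ is a smooth domain over
$\Q$.

Put $u=\lceil\sqrt b/2\rceil$. Apply Construction~\ref{con:short} with blocks of
type $u$, and let $Y$ be a resolution of $Y_0$. We take $R$ itself as dualizing
complex, so that $\omega=\omega_{Y/R}$. The Jacobian determinant gives a map
$\cO_Y\to\omega$. Since a smooth variety has rational singularities, the maps
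\begin{equation}\label{eq:rational}
R\to\RG(Y,\cO_Y)\to\RG(Y,\omega)
\end{equation}
are quasi-isomorphisms.

Let $\Psi$ be the \v{C}ech complex for a finite affine cover of $Y$. Extend
\eqref{eq:flag} by putting $\cF_i=0$ for $i\leq0$ and $\cF_i=\cF$ for $i\geq2t$.
For $\cL=\cO_Y$ or $\cL=\omega$, define
\[ T(\cL)^n=\bigoplus_q\Psi^q(\cF_{q-n}\otimes\cL), \]
with differential $\partial+(-1)^qD$. This differential has degree one, because
$D\cF_i\subset\cF_{i-1}$. The inclusions $\cF_i\subset\cF_{i+1}$ define an
injective operator $\tau$ of degree $-1$. Thus $T(\cL)$ is a differential graded
$R[\tau]$-module, and it is bounded above. We record two properties.

First, $T(\cL)_\infty=\Tot(\Psi(\cL)\otimes F)$. By \eqref{eq:rational}, the maps
\begin{equation}\label{eq:qis}
F\to T(\cO_Y)_\infty\to T(\omega)_\infty
\end{equation}
are quasi-isomorphisms.

Second, $T(\cL)/\tau$ has a finite filtration with quotients
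$\Psi(E_i\otimes\cL)[i]$. We use this in opposite ways for the two choices of
$\cL$.

For $\cL=\omega$, Lemma~\ref{lem:griffiths} and Proposition~\ref{prop:amp} show
that $\RG(Y,E_i\otimes\omega)[i]$ has no cohomology in degrees greater than $1$. By
Lemma~\ref{lem:cell}(1), the same is true of $T(\omega)$. The canonical truncation
$T'\subset T(\omega)$ in degrees at most $1$ is therefore quasi-isomorphic to
$T(\omega)$. It is an $R[\tau]$-submodule, since $\tau$ lowers degrees.

For $\cL=\cO_Y$, Grothendieck duality gives
\[ \RG(Y,E_i)\simeq\operatorname{RHom}_R\bigl(\RG(Y,E_i^\vee\otimes\omega),R\bigr). \]
The complex $\RG(Y,E_i^\vee\otimes\omega)$ is perfect, because $R$ is regular. It
has no cohomology above degree $4u-i$, so it has a finite projective model in
degrees at most $4u-i$. Hence $\RG(Y,E_i)[i]$ has a finite projective model in
degrees at least $-4u$. The same is then true of the iterated extension
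$T(\cO_Y)/\tau$. By Lemma~\ref{lem:cell}(2), there is a quasi-isomorphism
$M\to T(\cO_Y)$, where $M$ is finite cellular with generators in degrees at least
$-4u$.

The composite $M\to T(\cO_Y)\to T(\omega)$ is homotopic to a morphism
$M\to T'$. This morphism kills the generators of degree at least $2$. It therefore
factors through
\[ \overline M=M/M_{\geq2}, \]
which is finite cellular with generators in degrees $-4u,\dots,1$. In particular,
$\overline M_\infty$ has a flag with $4u+2$ layers.

We have shown that the quasi-isomorphism $M_\infty\to T(\omega)_\infty$ factors,
up to homotopy, through $\overline M_\infty$. By Lemma~\ref{lem:lift} and
\eqref{eq:qis}, the map $\overline M_\infty\to T(\omega)_\infty$ lifts up to
homotopy to $F$. The resulting composite
\[ M_\infty\to\overline M_\infty\to F \]
is a quasi-isomorphism between differential modules with flags. By
Lemma~\ref{lem:lift} again, it is a homotopy equivalence. Thus $F$ is a homotopy
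retract of $\overline M_\infty$, and $\level F\leq4u+2$. \qed

\medskip

Together with Lemma~\ref{lem:ghost}, this gives a statement about ordinary
complexes.

\begin{corollary}
Let $G$ be a bounded complex of finite free modules, of total rank $b\geq1$, over
a regular noetherian $\Q$-algebra $R$. Put $n=4\lceil\sqrt b/2\rceil+2$. Then every
composite of $n$ ghosts with source $G$ is zero. In particular, if an ideal
$I\subset R$ annihilates the cohomology of $G$, then every element of $I^n$ acts
nullhomotopically on $G$.
\end{corollary}

\subsection{Examples}

It remains to prove the lower bound in Theorem~\ref{thm:level}. We use the
following standard observation.

\begin{lemma}\label{lem:trunc}
Let $N$ be a finitely generated module over a noetherian local ring, with minimal
free resolution $P_\bullet$. Suppose that $n\geq1$ and $P_n\neq0$. Then the
truncation $G=(P_n\to\dots\to P_0)$ has level at least $n+1$.
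\end{lemma}

\begin{proof}
Let $\Omega^i$ be the $i$th syzygy of $N$. The composite
\[ G\to N\to\Omega^1[1]\to\dots\to\Omega^n[n] \]
is a composite of $n$ ghosts, if we combine the first two maps. Up to sign, it is
represented by the surjection $P_n\to\Omega^n$. If it were zero, this surjection
would factor through $P_n\to P_{n-1}$. Minimality would then give
$\Omega^n=\m\Omega^n$, which is false. Now apply Lemma~\ref{lem:ghost}.
\end{proof}

\begin{example}
Let $R=\Q[[x_1,\dots,x_d]]$ with $d\geq3$. Bruns's theorem \cite[Satz 3]{Bruns},
applied to the last map of the Koszul complex, gives an exact complex
\[ 0\to R\to R^d\to R^{2d-3}\to R^{2d-5}\to\dots\to R^3\to R \]
of length $d$. Its leftmost map factors through that of the Koszul complex, and so
has entries in $\m$. The cokernel at the right thus has projective dimension $d$.
Its minimal resolution has total rank at most $d^2-d+2$, and level at least $d+1$
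by Lemma~\ref{lem:trunc}. For $d=1,2$, the Koszul complex itself has these two
properties.

Given $b\geq2$, take the largest $d\geq1$ with $d^2-d+2\leq b$. Then
$b<d^2+d+2\leq(d+1)^2$. We obtain a differential module of rank at most $b$ and of
level greater than $\sqrt b$. This completes the proof of
Theorem~\ref{thm:level}.
\end{example}

\begin{example}\label{ex:singular}
Regularity cannot be omitted from Theorem~\ref{thm:level}, even for domains with
rational singularities. Over $R=\Q[[x,y,z,w]]/(xy-zw)$, the matrix factorization
\[ \begin{pmatrix}x&z\\ w&y\end{pmatrix},\qquad
\begin{pmatrix}y&-z\\ -w&x\end{pmatrix} \]
gives an infinite minimal free resolution all of whose terms have rank two. Its
truncation of length $n$ has rank $2n+2$ and level $n+1$.
\end{example}

\begin{remark}
Over a singular ring, then, the level can grow linearly with the rank, and
Theorem~\ref{thm:rank}(1) cannot be deduced from a bound on the level. Its proof
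uses only depth estimates on $Y$, and these do not depend on the singularities of
$R$.
\end{remark}

\end{document}
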